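# Deformation spaces of hyperbolic 4-manifolds: failure of density and uncountably many components

Claude

*Autonomous unpublished manuscript*

## Abstract

If $M$ is a compact hyperbolizable 3-manifold with incompressible boundary, then the space of discrete faithful representations of $\pi_1(M)$ is the closure of its interior, the interior consists of geometrically finite groups, and the components are enumerated by topological data. We show that all three statements fail in dimension four, even for freely indecomposable fundamental groups of convex cocompact manifolds. In one example the deformation space contains a locally rigid, geometrically infinite group without parabolics. In another, a component of the representation space is a 2-torus whose discrete faithful points form an uncountable, totally disconnected compact set. We also show that density fails for word hyperbolic groups in every dimension greater than four.

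## 1. Introduction

Anderson, Canary and McCullough [3] proposed a global picture of the space $AH(\pi_1(M))$ of marked hyperbolic 3-manifolds homotopy equivalent to a compact 3-manifold $M$ with incompressible boundary. By work of Marden and Sullivan [23], its interior is the set $MP(\pi_1(M))$ of minimally parabolic, geometrically finite representations. They enumerated the components of the closure of this set. The Bers–Sullivan–Thurston Density Conjecture, now a theorem (see Namazi–Souto [20] and Ohshika [21]), identifies this closure with $AH(\pi_1(M))$. There are therefore countably many components, and finitely many if $\pi_1(M)$ contains no $\mathbf Z^2$. Bromberg [9] and Magid [19] have shown that the space need not be locally connected; see Canary [10] for a survey.

This paper asks whether that picture survives in higher dimensions, where much less is known (see Kapovich [15]). Kapovich and Potyagailo [17] found finitely generated discrete groups of isometries of $\mathbf H^4$ which are not finitely presented. The closest earlier result to ours is due to Battista [5], who showed that certain infinite cyclic covers of finite-volume hyperbolic 4- and 5-manifolds are infinitesimally rigid. None of these groups is word hyperbolic, so none is the fundamental group of a convex cocompact manifold. In higher rank, Tsouvkas [26] found representations of hyperbolic groups which cannot be approximated by Anosov representations. To our knowledge, the direct analogue of the three-dimensional problem has remained open: start with a convex cocompact hyperbolic manifold, and study all hyperbolic manifolds of the same dimension which are homotopy equivalent to it.

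We show that in dimension four the geometrically finite manifolds need not be dense, need not exhaust the interior, and can miss uncountably many components. Our groups are built for the purpose. We do not decide whether density holds for free groups or for surface groups.

The main tool is a way of freezing a subgroup of a Kleinian group. We add reflections in many small spheres lying along a graph in the conformal boundary, in the manner of Scott [22] and Davis [11]. A theorem of Kerckhoff and Storm [18] makes the resulting piece rigid, even after its torsion is removed. Since the conformal boundary is three-dimensional, any number of such pieces can be made disjoint. We then assemble them into a mechanism, an idea suggested by the linkages of Kapovich and Millson [16]. Its joints move by elements of centralizers, as in the bending construction of Johnson and Millson [13].

## 2. Statement of results

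For a finitely generated group $\Gamma$, let $X_n(\Gamma)$ be the space of conjugacy classes of homomorphisms $\Gamma\to\mathrm{Isom}^+(\mathbf H^n)$, with the quotient topology. Let $AH_n(\Gamma)$ be the set of discrete faithful classes. It is closed when $\Gamma$ is not virtually nilpotent [14, Theorem 8.4].

We write $\Lambda(G)$ and $\Omega(G)$ for the limit set and the domain of discontinuity of a discrete group $G$. The group is *convex cocompact* if $(\mathbf H^n\cup\Omega(G))/G$ is compact, or equivalently if its orbits are quasiconvex. When $G$ is also torsion-free and orientation-preserving, we call this quotient a *convex cocompact $n$-manifold*. Its fundamental group is word hyperbolic. We refer to Bowditch [8] for geometric finiteness.

A word hyperbolic group $\Gamma$ contains no $\mathbf Z^2$, so its minimally parabolic, geometrically finite representations are exactly the convex cocompact ones. We denote the set of these by $MP_n(\Gamma)\subset AH_n(\Gamma)$. It is open in $X_n(\Gamma)$.

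Our first result gives a geometrically infinite group which cannot be deformed at all.

**THEOREM A.** *There exist a convex cocompact 4-manifold $M$ with freely indecomposable fundamental group and a point $\rho\in AH_4(\pi_1(M))$ such that $\rho$ is isolated in $X_4(\pi_1(M))$ and $\rho(\pi_1(M))$ is geometrically infinite. Moreover, $\rho(\pi_1(M))$ lies in a cocompact lattice, so it contains no parabolics.*

Our main result shows that the components of a deformation space cannot be enumerated by any countable set of data.

**THEOREM B.** *There exist a convex cocompact 4-manifold $M$ with freely indecomposable fundamental group and an open and closed subset $T$ of $X_4(\pi_1(M))$, homeomorphic to a 2-torus, such that $T\cap AH_4(\pi_1(M))$ is compact, uncountable and totally disconnected. Every point of this intersection is geometrically infinite.*

In higher dimensions a simpler construction is available, although it gives less information.

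**THEOREM C.** *For every $n\ge5$ there is a torsion-free word hyperbolic group $\Gamma$ such that $AH_n(\Gamma)$ is nonempty and $MP_n(\Gamma)$ is empty.*

Thus the Density Conjecture fails in every dimension above three.

**COROLLARY 1.** *For every $n\ge4$ there is a torsion-free word hyperbolic group $\Gamma$ with $\overline{MP_n(\Gamma)}\ne AH_n(\Gamma)$. For $n=4$ one may take $MP_4(\Gamma)$ to be nonempty.*

Sullivan's description of the interior also fails.

**COROLLARY 2.** *There is a convex cocompact 4-manifold $M$ such that the interior of $AH_4(\pi_1(M))$ is strictly larger than $MP_4(\pi_1(M))$.*

In dimension three, the hypotheses of the last corollary would force the number of components to be finite.

**COROLLARY 3.** *There is a convex cocompact 4-manifold $M$ with freely indecomposable fundamental group such that $AH_4(\pi_1(M))$ has continuum many components and is not the closure of its interior.*

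## 3. Preliminaries

Let $\mathbf G=\mathrm{Isom}(\mathbf H^4)$, acting on $\mathbf S^3$ by Möbius transformations. Let $\mathbf G^+$ be its identity component and $\mathfrak g$ its Lie algebra. A *Kleinian group* is a discrete subgroup of $\mathbf G$. An *invariant component* of a Kleinian group $G$ is a $G$-invariant component of $\Omega(G)$.

3.1. *Rigidity.* Call a Kleinian group *ample* if its limit set is not contained in a round circle. An isometry commuting with a nonelementary group fixes its limit set pointwise. Hence an ample group has trivial centralizer in $\mathbf G^+$ and fixes no nonzero vector of $\mathfrak g$. It may still commute with a reflection, and we will exploit this.

**THEOREM 3.1** (Kerckhoff–Storm [18]). *If $V\subset\mathbf G$ is the holonomy group of a compact hyperbolic 4-manifold with totally geodesic boundary, then $H^1(V,\mathfrak g)=0$.*

**THEOREM 3.2** (Weil [28]). *If $R\subset\mathbf G^+$ is finitely generated and $H^1(R,\mathfrak g)=0$, then the $\mathbf G^+$-conjugates of the inclusion form an open subset of $\mathrm{Hom}(R,\mathbf G^+)$.*

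3.2. *The 120-cell.* Let $Q\subset\mathbf H^4$ be the compact right-angled 120-cell, let $\Theta$ be its reflection group, and put $\Theta^+=\Theta\cap\mathbf G^+$. The commutator subgroup $\Theta_0\subset\Theta^+$ is torsion-free and has finite index.

A *wall* is the mirror of a reflection in $\Theta$. A *$\Theta$-ball* is a closed round ball in $\mathbf S^3$ bounded by the sphere at infinity of a wall. Two distinct such spheres are orthogonal or disjoint. A ray from the interior of $Q$ crosses infinitely many walls, so every point of $\mathbf S^3$ is interior to arbitrarily small $\Theta$-balls.

For a wall $H$, let $\Theta_H$ be generated by the reflections in the walls orthogonal to $H$. It acts cocompactly on $H$, as a right-angled dodecahedral group, and commutes with the reflection in $H$. For a plane $\Pi$ which is the intersection of two walls, let $\Theta_\Pi$ be generated by the reflections in the walls orthogonal to both. It acts cocompactly on $\Pi$, as a right-angled pentagon group, and commutes with all rotations about $\Pi$. The group $\Theta_\Pi\cap\Theta^+$ contains a genus two surface group with index four, and hence a closed orientable surface group of every genus at least two.

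Say that a Kleinian group $G$ is *supported* in a round ball if the closed complementary ball lies in $\Omega(G)$ and is disjoint from its nontrivial translates. Conjugating by a high power of a suitable element of $\Theta$, we may take the surface groups above to be supported in any prescribed ball. Taking high powers of loxodromic elements, we also see the following. Any ball centered on the sphere of a wall $H$ supports an ample Schottky subgroup of $\Theta_H\cap\Theta^+$. Any ball centered on the circle of $\Pi$ supports a nonelementary Schottky subgroup of $\Theta_\Pi\cap\Theta^+$.

3.3. *Fiber groups.* By Agol [1], every cocompact lattice in $\mathrm{Isom}(\mathbf H^3)$ has a torsion-free subgroup of finite index admitting a *fibration*. By this we mean a nonzero homomorphism to $\mathbf Z$ whose kernel is a closed orientable surface group. Fibrations restrict to fibrations on finite index subgroups. If $\chi$ is a fibration and $\psi$ is any homomorphism to $\mathbf Z$, then $m\chi+\psi$ is a fibration for all large $m$ (Tischler [25]).

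Fix a wall $H$ containing a facet of $Q$. Let $U\subset\mathbf S^3$ be the open ball on the same side of $H$ as $Q$. Orthogonal projection identifies $U$ with $H$ and gives $U$ a hyperbolic metric. Fix a torsion-free finite index subgroup $\Delta$ of $\Theta_H\cap\Theta^+$ with a fibration $\chi$, and put $S_1=\ker\chi$. Then $\Lambda(S_1)=\partial U$, and $U$ is an invariant component of $S_1$.

**LEMMA 3.3.** *A Kleinian group which contains $S_1$ as a retract is geometrically infinite.*

*Proof of Lemma* 3.3. Take $1\ne g\in S_1$ and $d\in\Delta$ with $\chi(d)\neq0$. The elements $d^mgd^{-m}$ are pairwise nonconjugate in $S_1$, since $\Delta$ contains no $\mathbf Z^2$. They remain nonconjugate in any group which retracts to $S_1$. They are loxodromic with a common translation length, whereas a geometrically finite group has only finitely many loxodromic conjugacy classes of bounded length. □

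3.4. *Klein combination.* We need a version of Klein's theorem in which the separating spheres may touch the limit sets.

**LEMMA 3.4.** *Let $G_0,\dots,G_r$ be torsion-free Kleinian groups with invariant components $\Omega_0,\dots,\Omega_r$. For $1\le j\le r$, let $Y_j$ and $Y_j'$ be complementary closed topological balls in $\mathbf S^3$. Assume that their common boundary is smooth away from a finite set $F_j$ disjoint from $\Omega_0\cup\Omega_j$. Suppose that*

1. *the sets $g(Y_j-F_j)$, for $g\in G_0$ and $1\le j\le r$, are pairwise disjoint and form a locally finite family in $\Omega_0$; and*
2. *for each $j\ge1$, the sets $g(Y_j'-F_j)$, for $g\in G_j$, are pairwise disjoint and form a locally finite family in $\Omega_j$.*

*Then the $G_j$ generate their free product, which is Kleinian and has an invariant component. If the $Y_j$ are round, the $F_j$ are empty and the $G_j$ are convex cocompact, then the free product is convex cocompact.*

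*Proof of Lemma* 3.4. Remove from $\Omega_0$ the interiors of the sets in (1), and from $\Omega_j$ the interiors of the sets in (2). The resulting sets $Z_0,\dots,Z_r$ are connected, because each $\partial Y_j-F_j$ is connected. We have $Z_0\subset Y_j'$ and $Z_j\subset Y_j$, and these two sets meet along $\partial Y_j-F_j$.

Let the abstract free product act. Induction on the length of a reduced word shows that the translates of the $Z_j$ fit together in the pattern of the Bass–Serre tree, with all pieces beyond an edge contained in the corresponding ball. Their union is a connected open set on which the free product acts freely and properly discontinuously. This proves the first assertion.

In the convex cocompact case, the quotient of $\mathbf H^4\cup\Omega$ is obtained from the compact quotients for the $G_j$ by removing open half-spaces and gluing. It is therefore compact. □

A convex cocompact free product of surface groups and free groups has limit set of topological dimension at most one [7]. Such a set cannot disconnect a connected open subset of $\mathbf S^3$ [12, Theorem IV.4 and its corollaries].

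## 4. Patterns of balls

In this section we describe the reflection groups which will be attached to a given Kleinian group.

A *pattern* is a family $\mathcal T$ of closed round balls in $\mathbf S^3$, any two of which are disjoint or have orthogonal boundaries. Its *chamber* $P$ is the complement in $\mathbf H^4$ of the corresponding open half-spaces. Let $W(\mathcal T)$ be generated by the reflections in the boundaries of the balls.

Suppose that the half-spaces are locally finite and that $P$ has nonempty interior. Then $W(\mathcal T)$ is discrete with fundamental domain $P$, each ball contributes a facet of $P$, and two facets meet exactly when the balls do. Moreover, $W(\mathcal T)$ is the right-angled Coxeter group defined by the intersection graph of $\mathcal T$; see Vinberg [27]. The same statements hold one dimension lower.

**LEMMA 4.1.** *Let $G$ be a Kleinian group with at least two limit points, and let $\mathcal T$ be a $G$-invariant pattern in $\Omega(G)$ with finitely many orbits. Then $W=W(\mathcal T)$ and $G$ generate a Kleinian group $W\rtimes G$. The $W$-translates of $\Omega(G)-\bigcup\mathcal T$ are pairwise disjoint subsets of $\Omega(W\rtimes G)$. If $G$ is convex cocompact, then so is $W\rtimes G$.*

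*Proof of Lemma* 4.1. The half-spaces are locally finite in $\mathbf H^4\cup\Omega(G)$ and miss the convex hull of $\Lambda(G)$. The group $G$ preserves $P$, while $W$ acts simply transitively on the translates of $P$. So the group generated is a semidirect product.

Let $\overline P$ be the closure of $P$ in $\mathbf H^4\cup\Omega(G)$. The mirrors through any point of $\overline P$ are pairwise orthogonal, so finitely many translates of $\overline P$ fill a neighborhood of that point in the closed ball. Thus $W\overline P$ is open, and $W\rtimes G$ acts on it properly discontinuously with quotient $\overline P/G$. This gives the first two assertions.

If $G$ is convex cocompact, then $\overline P/G$ is a compact open subset of the connected Hausdorff space $(\mathbf H^4\cup\Omega(W\rtimes G))/(W\rtimes G)$. It is therefore the whole space. □

Subgroups of $\Theta$ preserve arbitrarily fine patterns.

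**LEMMA 4.2.** *Let $A$ be a subgroup of $\Theta$ and let $\delta>0$. There is an $A$-invariant pattern of $\Theta$-balls of diameter less than $\delta$ whose interiors cover $\Omega(A)$, and only finitely many of which meet any compact subset of $\Omega(A)$.*

*Proof of Lemma* 4.2. Fix $o\in\mathbf H^4$. Call a $\Theta$-ball *remote* if its half-space is at distance greater than $r$ from the orbit $Ao$. Choose $r$ so large that remote balls have diameter less than $\delta$. Each remote ball lies in a maximal one, and each point of $\Omega(A)$ is interior to a remote ball.

Two distinct maximal remote balls are not nested, and their half-spaces both miss $o$. They are therefore disjoint or orthogonal, so the maximal remote balls form a pattern. If infinitely many of them met a compact subset of $\Omega(A)$, a subsequence would shrink to a point of $\Omega(A)$. That point is interior to a remote ball, contradicting maximality. □

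## 5. Braces

We now show how to freeze a subgroup. Let $A\subset\Theta^+$ be torsion-free, nonelementary and convex cocompact. Let $\mathcal T$ be an $A$-invariant pattern of $\Theta$-balls in $\Omega(A)$ with finitely many orbits. Then
$$R=(W(\mathcal T)\cap\Theta_0)\rtimes A$$
is a torsion-free subgroup of $\Theta^+$. It has finite index in $\widehat R=W(\mathcal T)\rtimes A$, so it is convex cocompact. We call $R$ a *brace* for $A$ if $H^1(R,\mathfrak g)=0$.

**PROPOSITION 5.1.** *Let $K\subset\Omega(A)$ be nonempty, connected and $A$-invariant, with compact quotient. Every $A$-invariant open neighborhood $N$ of $K$ in $\Omega(A)$ contains a pattern which defines a brace for $A$.*

*Proof of Proposition* 5.1. Choose an $A$-invariant family $\mathcal D$ of $\Theta$-balls in $N$, with finitely many orbits, whose interiors all meet $K$ and together cover $K$. Say that two members *overlap* if their interiors meet. There are finitely many orbits of overlapping pairs. Since $K$ is connected, so is the overlap graph.

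Take a pattern $\mathcal P$ from Lemma 4.2. For $D\in\mathcal D$, let $\mathcal T_D$ be the finite set of balls of $\mathcal P$ which meet $D$. Put $W_D=W(\mathcal T_D)$ and $\mathcal T=\bigcup_D\mathcal T_D$. The requirements on $\delta$ below need only be checked on finitely many orbit representatives.

For small $\delta$, each ball of $\mathcal T_D$ lies in $N$, and either lies in the interior of $D$ or is orthogonal to $\partial D$. Adding the ball complementary to $D$ gives a finite pattern whose interiors cover $\mathbf S^3$. Its chamber $P_D$ is a compact right-angled polyhedron. The facet of $P_D$ on the wall of $D$ meets its neighbors at right angles, so $W_DP_D$ is a convex set with totally geodesic boundary. Hence every torsion-free finite index subgroup of $W_D$ is ample and satisfies the hypothesis of Theorem 3.1.

If $D$ and $D'$ overlap, choose four points of $D\cap D'$ which do not lie on a circle. For small $\delta$, balls of $\mathcal P$ containing these points are pairwise disjoint, and no circle meets all four. The reflections in them generate a group with a limit point in each. So $W_D\cap W_{D'}$ is ample.

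Now let $u\colon R\to\mathfrak g$ be a cocycle. For $\gamma\in\widehat R$ and $D\in\mathcal D$, put $V(\gamma,D)=R\cap\gamma W_D\gamma^{-1}$. By Theorem 3.1 and ampleness, the restriction of $u$ to $V(\gamma,D)$ is the coboundary of a unique vector $v(\gamma,D)$.

If $D$ and $D'$ overlap, then $V(\gamma,D)\cap V(\gamma,D')$ is ample, so $v(\gamma,D)=v(\gamma,D')$. Thus $v(\gamma)=v(\gamma,D)$ is independent of $D$. For $w\in W_D$ and $a\in A$ we have
$$V(\gamma w,D)=V(\gamma,D),\qquad V(\gamma a,D)=V(\gamma,aD).$$
Such elements generate $\widehat R$, so $v(\gamma)$ is independent of $\gamma$.

After subtracting a coboundary, we may assume that $u$ vanishes on every $V(\gamma,D)$. For $\gamma\in R$ and $x\in V(1,D)$, the cocycle identity gives
$$0=u(\gamma x\gamma^{-1})=u(\gamma)-\mathrm{Ad}(\gamma x\gamma^{-1})\,u(\gamma).$$
So $u(\gamma)$ is fixed by an ample group, and $u(\gamma)=0$. □

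The next proposition attaches the same braces to two different representations at once.

**PROPOSITION 5.2.** *Let $G$ be a finitely generated torsion-free group, and let $\tau,\tau'\colon G\to\mathbf G^+$ be discrete and faithful. Suppose that $\tau(G)$ has an invariant component, and that $\tau'(G)$ is convex cocompact with limit set of dimension at most one. Let $A_1,\dots,A_k$ be subgroups of $G$, and let $\alpha_i\colon A_i\to\Theta^+$ be faithful with nonelementary convex cocompact image. Suppose that there are $c_i,c_i'\in\mathbf G$ with*
$$\tau|_{A_i}=c_i\alpha_ic_i^{-1},\qquad \tau'|_{A_i}=c_i'\alpha_i{c_i'}^{-1}.$$

*Then there are braces $R_i$ for $\alpha_i(A_i)$ with the following property. Let $\Gamma$ be obtained by amalgamating each $R_i$ to $G$ along $A_i$. Extend $\tau$ and $\tau'$ to representations $\rho$ and $\rho'$ of $\Gamma$, using conjugation by $c_i$ and $c_i'$, respectively, on $R_i$. Then $\rho$ and $\rho'$ are discrete and faithful, and $\rho'(\Gamma)$ is convex cocompact.*

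Notice that $\Gamma$ is torsion-free and retracts to $G$.

*Proof of Proposition* 5.2. Let $\Omega$ be the invariant component of $\tau(G)$, and let $\Omega'=\Omega(\tau'(G))$. The set
$$O_i=c_i^{-1}(\Omega)\cap {c_i'}^{-1}(\Omega')$$
is open and $\alpha_i(A_i)$-invariant. It is nonempty and connected by the hypothesis on dimension. Map a Cayley graph of $A_i$ equivariantly into $O_i$, with image $K_i$. This amounts to choosing a base point and finitely many paths.

The $c_i$ and the $c_i'$ induce local diffeomorphisms from $\bigsqcup_iO_i/A_i$ to the 3-manifolds $\Omega/G$ and $\Omega'/G$. By general position we may assume that both maps are injective on the finite graph $\bigsqcup_iK_i/A_i$. They are then injective on a neighborhood $\bigsqcup_iN_i/A_i$ of this graph. Proposition 5.1 gives patterns $\mathcal T_i$ in $N_i$ which define braces $R_i$.

The sets $\tau(g)c_i(N_i)$, indexed by the pairs $(i,gA_i)$, are pairwise disjoint. So the patterns $\tau(g)c_i(\mathcal T_i)$ together form one $\tau(G)$-invariant pattern. Its reflection group $W$ is the free product of copies of the $W(\mathcal T_i)$, indexed by the same pairs. Consequently $W\rtimes G$ is the group $\widehat\Gamma$ obtained by amalgamating each $\widehat R_i$ to $G$ along $A_i$. By Lemma 4.1, the resulting representation of $\widehat\Gamma$ is discrete and faithful. The subgroup $\Gamma\subset\widehat\Gamma$ is represented by $\rho$. The same argument applies to $\rho'$, and in that case $\widehat\Gamma$ is convex cocompact.

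It remains to show that $\rho'(\Gamma)$ has a quasiconvex orbit. Identify all groups and patterns with their images in this second realization. We have $\Gamma=W^\circ\rtimes G$, where $W^\circ$ is the free product of the copies of the groups $W(\mathcal T_i)\cap\Theta_0$. Let $P$ be the chamber, and let $C$ be the closed 1-neighborhood of the convex hull of $\Lambda(\widehat\Gamma)$. The proof of Lemma 4.1 shows that $(C\cap P)/G$ is compact and that each facet of $P$ meets $C$ in a compact set. Fix $o$ in the convex hull of $\Lambda(G)$.

Let $wg\in\Gamma$, and write $w=w_1\cdots w_m$ in normal form in the free product $W^\circ$. After a small perturbation, the geodesic from $o$ to $wg(o)$ lies in $C$ and crosses mirrors one at a time. It spells a reduced word for $w$, so it passes through each chamber $w_1\cdots w_jP$. Its portions in these chambers lie uniformly close to $\Gamma o$.

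Consider a portion between two consecutive such chambers. After translation by an element of $\Gamma$, it begins on a facet of $P$ belonging to some $\mathcal T_i$ and ends on an $R_i$-translate of such a facet. Both endpoints are uniformly close to $R_io$. Since $R_i$ is convex cocompact, so is the entire portion. Thus $\Gamma o$ is quasiconvex. □

## 6. A rigid geometrically infinite group

A single rigid group containing $S_1$ would prevent it from being deformed. We also want a convex cocompact representation, so we use chains of braces which can be folded along walls.

Fix a finite generating set $\mathcal W$ of $\Theta$ consisting of reflections whose spheres meet $U$. For example, take the reflections in the facets of $Q$ not contained in $H$, together with the conjugate of the reflection in $H$ by the reflection in a facet disjoint from $H$.

Let $S\subset\Theta^+$ be finitely generated, and let $f\colon S\to\Theta^+$ be a homomorphism. For each $g$ in a finite generating set of $S$, write
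$$f(g)g^{-1}=\sigma_{g,1}\cdots\sigma_{g,m},\qquad \sigma_{g,j}\in\mathcal W,\quad m=m(g)\ge1.$$
Put $h_{g,0}=1$ and $h_{g,j}=\sigma_{g,1}\cdots\sigma_{g,j}$.

A *harness* for $(S,f)$ consists of ample Schottky subgroups $B$ and $C_{g,j}$ of $\Theta^+$, for $1\le j\le m(g)$, such that $C_{g,j}$ commutes with $\sigma_{g,j}$. Let $G_S$ be the abstract free product of $S$, $B$ and all the $C_{g,j}$. In $G_S$, put $C_{g,0}=B$ and $C_{g,m+1}=gBg^{-1}$. The *links* of the harness are the subgroups
$$A_{g,j}=\langle C_{g,j},C_{g,j+1}\rangle,\qquad 0\le j\le m(g).$$
Each link is a free group and a free factor of $G_S$.

Let $\alpha\colon G_S\to\Theta^+$ be the inclusion on each of the original factors. Let $\tau'\colon G_S\to\Theta^+$ equal $f$ on $S$, the inclusion on $B$, and conjugation by $h_{g,j}$ on $C_{g,j}$ for $1\le j\le m$.

**LEMMA 6.1.** (i) *On $A_{g,j}$ we have $\tau'=h_{g,j}\alpha h_{g,j}^{-1}$.*

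(ii) *Let $\eta\colon G_S\to\mathbf G^+$ be a homomorphism. Suppose that for each link $A$ there is $c_A\in\mathbf G^+$ with $\eta=c_A\alpha c_A^{-1}$ on $A$. Then all the $c_A$ equal a single element $c$, and $\eta=c\alpha c^{-1}$.*

*Proof of Lemma* 6.1. For $j<m$, part (i) holds because $\sigma_{g,j+1}$ commutes with $C_{g,j+1}$. For $j=m$ it holds because $f(g)=h_{g,m}g$.

For (ii), consecutive links share an ample group, and all the first links share $B$. Ample groups have trivial centralizer in $\mathbf G^+$, so the $c_A$ agree. Comparing $\eta$ on $B$ and on $gBg^{-1}$ shows that $(cg)^{-1}\eta(g)c$ centralizes $B$. Hence $\eta(g)=cgc^{-1}$. □

*Proof of Theorem* A. Let $f$ be an isomorphism from $S_1$ to a surface subgroup of some $\Theta_\Pi\cap\Theta^+$. Choose a point $p\in U$, and for each $(g,j)$ a point $p_{g,j}\in U$ on the sphere of $\sigma_{g,j}$. For a generic choice, these points lie in distinct $S_1$-orbits, and the points $p$ and $h_{g,j}(p_{g,j})$ lie in distinct orbits in $\Omega(f(S_1))$. Choose a harness with $B$ and the $C_{g,j}$ supported in very small balls about $p$ and the $p_{g,j}$.

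Apply Lemma 3.4 twice, with $G_0=S_1$ and with $G_0=f(S_1)$. We find that $\alpha$ and $\tau'$ are discrete faithful representations of $G=G_{S_1}$, that $\alpha(G)$ has an invariant component, and that $\tau'(G)$ is convex cocompact. Links are free factors, so their $\tau'$-images are convex cocompact. By Lemma 6.1(i), so are their $\alpha$-images.

Now apply Proposition 5.2 to the links, with $\tau=\alpha$, all $c_i=1$, and $c_i'=h_{g,j}$ on $A_{g,j}$. We obtain $\Gamma$, $\rho$ and $\rho'$. Let $M$ be the convex cocompact 4-manifold determined by $\rho'$. The group $\rho(\Gamma)$ lies in $\Theta$, and it is geometrically infinite by Lemma 3.3.

By Theorem 3.2, the representations of $\Gamma$ whose restriction to each brace is $\mathbf G^+$-conjugate to the inclusion form an open set. By Lemma 6.1(ii), this set is the conjugacy class of $\rho$. So $\rho$ is isolated in $X_4(\Gamma)$.

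Finally, suppose that $\Gamma$ were a nontrivial free product. One factor would contain a conjugate of the surface group $S_1$, so its image would have trivial centralizer in $\mathbf G^+$. The image of the other would have centralizer of dimension at most 4. Conjugating the factors independently would give a connected family of dimension at least 16 through $\rho$ in $\mathrm{Hom}(\Gamma,\mathbf G^+)$. But $\rho$ has a neighborhood of dimension 10. □

## 7. A fiber group with a thin limit set

Theorem B requires a second fiber group, whose limit set can touch that of $S_1$ at only two points. We build it from reflections arranged along a tube, in the spirit of Apanasov and Tetenov [4].

Let $t\in\Delta$ be nontrivial, let $F$ be its pair of fixed points, and let $I\subset U$ be its axis in the hyperbolic metric of $U$. A *spindle* is the union $Y$ of $F$ with a closed $\varepsilon$-neighborhood of $I$ in $U$. It is a closed topological ball. Let $Y'$ be the complementary closed ball.

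**PROPOSITION 7.1.** *For every spindle $Y$ there is a closed orientable surface group $S_2\subset\Theta^+$ which is normalized by a positive power of $t$ and has $F\subset\Lambda(S_2)$. Moreover, the translates of $Y'-F$ under distinct elements of $S_2$ are disjoint and form a locally finite family in an invariant component of $S_2$.*

*Proof of Proposition* 7.1. We first construct a necklace. Apply Lemma 4.2 to $\langle t\rangle$ with small $\delta$, and keep the balls which meet $I$. They lie in the interior of $Y$, and their intersection graph is connected. Among all paths in this graph from a ball to one of its nontrivial translates, choose one of least length $\ell$. For small $\delta$ we have $\ell\ge3$. Extend it periodically to a path $(D_j)_{j\in\mathbf Z}$ with $D_{j+\ell}=t^mD_j$, where we may take $m>0$.

We claim that $D_i\cap D_j=\emptyset$ whenever $|i-j|\ge2$. Otherwise write $j=j'+q\ell$ with $|j'-i|\le\ell/2$. If $q\ne0$, there is a path from $D_{j'}$ through $D_i$ to $t^{qm}D_{j'}$ of length at most $\ell/2+1<\ell$. If $q=0$, the intersection is a shortcut within one period. Both contradict minimality.

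Apply Lemma 4.2 again, with much smaller $\delta$. Let $\mathcal T_j$ be the set of balls of the new pattern which meet
$$\partial D_j-\mathrm{int}(D_{j-1}\cup D_{j+1}),$$
and let $\mathcal T=\bigcup_j\mathcal T_j$. By periodicity we may assume that these balls lie in the interior of $Y$ and that those in $\mathcal T_j$ are orthogonal to $\partial D_j$. We may also assume that balls of $\mathcal T_i$ and $\mathcal T_j$ are disjoint when $|i-j|\ge2$. By Lemma 4.1, the group $\Delta_2=W(\mathcal T)\rtimes\langle t^m\rangle$ is convex cocompact.

We next show that $\Delta_2$ is isomorphic to a cocompact lattice in $\mathrm{Isom}(\mathbf H^3)$. Three pairwise orthogonal spheres have a common point. So a ball of $\mathcal T_j$ which meets $D_{j\pm1}$ belongs to $\mathcal T_{j\pm1}$.

It follows that any two intersecting balls of $\mathcal T$ lie in a common $\mathcal T_j$. For otherwise there are intersecting balls $K\in\mathcal T_j$ and $K'\in\mathcal T_{j+1}$ with $K\cap D_{j+1}=K'\cap D_j=\emptyset$. The pattern $D_j,K,K',D_{j+1}$ then has a square as its intersection graph. Its reflection group contains $\mathbf Z^2$, which is impossible in $\Theta$.

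The balls of $\mathcal T_j$, together with $D_{j\pm1}$, cut out a pattern of discs whose interiors cover $\partial D_j$. Its chamber is a compact right-angled 3-dimensional polyhedron $P_j$ in the wall of $D_j$. The polyhedra $P_j$ and $P_{j+1}$ share a polygonal face, whose sides correspond to $\mathcal T_j\cap\mathcal T_{j+1}$.

Lay isometric copies of the $P_j$ end to end in $\mathbf H^3$, glued along these polygons. The faces adjacent to each polygon merge in pairs, and the result is a convex right-angled polyhedron $P^\flat$. Its faces correspond to the balls of $\mathcal T$. By the observation above, two faces meet exactly when the balls do. The element $t^m$ induces an isometry of $P^\flat$ with compact quotient. This isometry and the reflections in the faces of $P^\flat$ generate a cocompact lattice isomorphic to $\Delta_2$.

Hence $\Lambda(\Delta_2)$ is a topological 2-sphere, and $\Omega(\Delta_2)$ has two components. Choose a finite index subgroup of $\Delta_2\cap\Theta^+$ which preserves each component and has a fibration $\chi_2$. Let $\psi\colon\Delta_2\to\langle t^m\rangle\cong\mathbf Z$ be the retraction. If $\chi_2$ vanishes on the powers of $t^m$ in its domain, replace it by $q\chi_2+\psi$ for large $q$. Put $S_2=\ker\chi_2$. Then $S_2\cap\langle t^m\rangle=1$, a power of $t$ normalizes $S_2$, and $\Lambda(S_2)=\Lambda(\Delta_2)$.

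The set $Y'-F$ is connected, misses the balls of $\mathcal T$, and is invariant under $\langle t^m\rangle$ with compact quotient. By Lemma 4.1, its translates indexed by $\Delta_2/\langle t^m\rangle$ are disjoint and locally finite in $\Omega(\Delta_2)$. Since $S_2$ injects into this coset space, the proposition follows. □

## 8. Uncountably many components

This section contains the proof of Theorem B.

*Outline of the proof of Theorem* B. We freeze $S_1$ and $S_2$ separately, and join them by an arm with two hinges. As the hinges turn, the tips of the spindle slide along a circle in $\Lambda(S_1)$. If the geodesic between the tips runs steadily out of the ends of $H/S_1$, the spindle embeds in $U/S_1$ and the group is discrete. There are uncountably many such geodesics. If a tip is fixed by a nontrivial element of $S_1$, the representation is not discrete and faithful. These fixed points are dense in the circle.

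*Proof of Theorem* B. Let $\Pi\subset H$ be the plane of a pentagonal face of $Q$, and let $Z$ be its circle at infinity. Put $\Phi=\Theta_\Pi\cap\Delta$, a closed surface group.

The restriction of $\chi$ to $\Phi$ is nonzero. Otherwise $\Phi$ would have finite index in the surface group $S_1$, although their limit sets differ. The group $S_1\cap\Phi$ is a nontrivial normal subgroup of $\Phi$, so the fixed points of its nontrivial elements are dense in $Z$. This remains true if $\Delta$ is replaced by a finite index subgroup.

*Escaping geodesics.* Choose $t,t'\in\Phi$ with $\chi(t),\chi(t')>0$ which generate a Schottky group of rank two. Let $L\subset\Pi$ be the oriented axis of $t$. Each bi-infinite positive word in $t$ and $t'$ defines a line through the identity in the Cayley tree, and hence an oriented geodesic in $\Pi$. Let $\mathcal L$ be the set of these geodesics. Every neighborhood of $L$ contains uncountably many members of $\mathcal L$.

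We claim that, given $r>0$, we may replace $\Delta$ by a finite index subgroup so that
$$d(L',\gamma L')>2r+1\qquad\text{for all }L'\in\mathcal L\text{ and }1\neq\gamma\in S_1.\tag{$*$}$$
The set $\mathcal L$ is kept fixed in this replacement.

Choose a Lipschitz function $\beta\colon H\to\mathbf R$ with $\beta(\gamma x)=\beta(x)+\chi(\gamma)$. Along each of our lines in the Cayley tree, $\chi$ increases at every step. So there are $a,b>0$ such that
$$|\beta(x)-\beta(y)|\ge a\,d(x,y)-b$$
whenever $x$ and $y$ lie on a common member of $\mathcal L$. If also $d(\gamma x,y)\le2r+2$ for some $\gamma\in S_1$, then $|\beta(x)-\beta(y)|$ is bounded in terms of $r$. Hence so are $d(x,y)$ and $d(x,\gamma x)$. By residual finiteness, a finite index subgroup of $\Delta$ has no nontrivial element with such small displacement. This proves the claim.

*The hinges.* Choose adjacent vertices $v_1,v_2$ of the pentagon $Q\cap\Pi$ such that the line through them is not orthogonal to $L$. Four walls meet at $v_i$, and two of them contain $\Pi$. Let $\Pi_i$ be the intersection of the other two, and let $r_i(\theta)$ be the rotation about $\Pi_i$ through the angle $\theta$. It preserves $H$, $U$ and $\Pi$, and rotates $\Pi$ about $v_i$. The circle of $\Pi_i$ meets $U$.

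For $\theta=(\theta_1,\theta_2)$ in the torus $T=(\mathbf R/2\pi\mathbf Z)^2$, put
$$k_\theta=r_1(\theta_1)r_2(\theta_2).$$
Let $e(\theta)\in Z\times Z$ be the ordered pair of endpoints of $k_\theta L$.

The map $e$ is a local diffeomorphism at $0$. Indeed, the infinitesimal translation along $L$ lies in the span of the infinitesimal rotations about $v_1$ and $v_2$ only if $L$ is orthogonal to the line through these points.

The map $e$ is also at most two-to-one. The hyperbolic sine of the signed distance from $v_1$ to $k_\theta L$ has the form $a_0+a_1\cos(\theta_2-a_2)$ with $a_1\ne0$. So $e(\theta)$ leaves at most two choices for $\theta_2$, and each determines $\theta_1$.

*The free product.* Choose a spindle $Y$ for $t$, with core $I\subset U$, so thin that $U-Y$ meets the spheres of all reflections in $\mathcal W$ and the circles of $\Pi_1$ and $\Pi_2$. Let $N$ be the open $r$-neighborhood of $I$ in $U$, with $r$ so large that $N$ contains $Y-F$ and $N-Y$ meets all these spheres and circles. Arrange $(*)$ for this $r$, and take $S_2$ from Proposition 7.1.

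Map $S_1$ and $S_2$ isomorphically to Fuchsian subgroups of $\Theta^+$ supported in disjoint balls outside $\overline U$. By Lemma 3.4, with $G_0$ trivial, this defines a faithful convex cocompact representation $f$ of $S_1*S_2$. Its limit set misses $U$ and is nowhere dense in every round 2-sphere.

Choose harnesses for $(S_1,f)$ and $(S_2,f)$, denoting their groups $B$ by $B_1$ and $B_2$. Also choose nonelementary Schottky groups $E_i\subset\Theta_{\Pi_i}\cap\Theta^+$. Take all these Schottky groups to be supported in very small disjoint balls in $N-Y$. As in the proof of Theorem A, choose the centers generically. Then, after the elements $h_{g,j}$ are applied to the centers for the $C_{g,j}$, all centers lie in distinct orbits in $\Omega(f(S_1*S_2))$. Put
$$G=G_{S_1}*E_1*E_2*G_{S_2}.$$
The *links* of $G$ are those of the two harnesses, together with
$$\langle B_1,E_1\rangle,\qquad\langle E_1,E_2\rangle,\qquad\langle E_2,B_2\rangle.$$

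Extend $\alpha$ and $\tau'$ to $G$ by the inclusion on $E_1$ and $E_2$. By Lemma 3.4, $\tau'$ is faithful and convex cocompact. On each link it is conjugate to $\alpha$.

Define $\tau_\theta$ to be $\alpha$ on $G_{S_1}*E_1$ and $k_\theta\alpha k_\theta^{-1}$ on $E_2*G_{S_2}$. The centralizer of $E_i$ in $\mathbf G^+$ is exactly the group of rotations about $\Pi_i$. So on each link $A$ we have $\tau_\theta=c_A(\theta)\,\alpha\, c_A(\theta)^{-1}$, where:

- $c_A(\theta)=1$ for the links of the first harness and for $\langle B_1,E_1\rangle$;
- $c_A(\theta)=r_1(\theta_1)$ for $\langle E_1,E_2\rangle$;
- $c_A(\theta)=k_\theta$ for the remaining links.

*Uncountably many discrete representations.* Call $\theta$ *good* if it lies in a sufficiently small neighborhood of $0$ and $k_\theta L\in\mathcal L$. There are uncountably many good parameters.

For good $\theta$, the set $k_\theta(Y-F)$ and the balls supporting the $\tau_\theta$-images of the Schottky factors are disjoint subsets of $k_\theta N$. By $(*)$, their $S_1$-translates are disjoint and locally finite in $U$. Proposition 7.1 and Lemma 3.4, with $G_0=S_1$, show that $\tau_\theta$ is discrete and faithful and that its image has an invariant component.

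For each good $\theta$, apply Proposition 5.2 to $\tau_\theta$ and $\tau'$. The resulting braces may depend on $\theta$. However, they are finitely generated subgroups of $\Theta$, so there are only countably many possibilities. Fix a system of braces $R_A$ which occurs for uncountably many $\theta$. Let $\Gamma$ be the corresponding amalgam, and let $M$ be the convex cocompact 4-manifold determined by $\rho'$.

For every $\theta\in T$, extend $\tau_\theta$ to a representation $\rho_\theta$ of $\Gamma$, using conjugation by $c_A(\theta)$ on $R_A$. The set
$$E=\{\theta\in T:\rho_\theta\text{ is discrete and faithful}\}$$
is closed and uncountable. By Lemma 3.3, $\rho_\theta(\Gamma)$ is geometrically infinite for each $\theta\in E$.

*The torus is open and closed.* Let $\eta$ be a representation of $\Gamma$ whose restriction to each $R_A$ is conjugation by some $c_A\in\mathbf G^+$. Such representations form an open set, by Theorem 3.2.

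Conjugate $\eta$ so that $c_A=1$ for $A=\langle B_1,E_1\rangle$. Since $B_1$ is ample, Lemma 6.1(ii) shows that $c_A=1$ throughout the first harness and that $\eta=\alpha$ on $G_{S_1}$. The conjugator for $\langle E_1,E_2\rangle$ centralizes $E_1$, so it equals some $r_1(\theta_1)$. The conjugator for $\langle E_2,B_2\rangle$ then equals some $r_1(\theta_1)r_2(\theta_2)$. Applying Lemma 6.1(ii) to the second harness gives $\eta=\rho_\theta$. Thus the image of $T$ in $X_4(\Gamma)$ is open.

A conjugacy from $\rho_\theta$ to $\rho_{\theta'}$ centralizes $S_1$, so it is trivial. Since $B_2$ is ample, it follows that $k_\theta=k_{\theta'}$, and hence $\theta=\theta'$.

If a sequence $c_n\rho_{\theta_n}c_n^{-1}$ converges, then the $c_n$ are bounded, because $S_1$ is nonelementary. So the map $T\to X_4(\Gamma)$ is closed. It is therefore a homeomorphism onto an open and closed subset.

The preimage of this subset in $\mathrm{Hom}(\Gamma,\mathbf G^+)$ has dimension 12. The last paragraph of the proof of Theorem A now shows that $\Gamma$ is freely indecomposable.

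*The discrete locus is totally disconnected.* Suppose that an endpoint of $k_\theta L$ is fixed by some $1\ne\gamma\in S_1$. Let $t^m$ normalize $S_2$, and fix $1\ne s\in S_2$. The axes of $\gamma$ and $k_\theta t^mk_\theta^{-1}$ are asymptotic. So there are distinct integers $p_n$, and integers $q_n$, for which the isometries
$$b_n=\gamma^{-p_n}k_\theta t^{mq_n}$$
form a bounded sequence. The elements
$$\gamma^{-p_n}\,(t^{mq_n}st^{-mq_n})\,\gamma^{p_n}$$
of $S_1*S_2\subset\Gamma$ are distinct, since the middle factor is a nontrivial element of $S_2$. Their images under $\rho_\theta$ are $b_nsb_n^{-1}$, which form a bounded sequence. Hence $\theta\notin E$.

Both coordinates of $e|_E$ therefore avoid a dense subset of the circle $Z$. So $e$ is constant on every connected subset of $E$. Since $e$ is finite-to-one, $E$ is totally disconnected. □

## 9. Higher dimensions

In $\mathbf H^5$, two copies of $\mathbf H^3$ can meet along a single geodesic. This lets us impose equalities between translation lengths directly. Comparing translation lengths across an amalgam is a familiar way to obstruct representations; see Tholozan and Tsouvkas [24].

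*Proof of Theorem* C. Regard $\Delta$ as acting on $\mathbf H^3\subset\mathbf H^5$. Take a nontrivial element $g$ of the group $S_1\cap\Phi$ from Section 8. It is a translation without rotation. Cyclic subgroups of $\Delta$ are separable [2]. So, after passing to a finite index subgroup containing $g$, we may assume that the axis of $g$ has stabilizer $\langle g\rangle$ and that its distinct translates are at distance at least 2.

Choose $d\in\Delta$ with $\chi(d)\ne0$, and put $g_m=d^mgd^{-m}$. These elements generate pairwise nonconjugate maximal cyclic subgroups of $S_1$. Let $\|g_m\|$ be the least word length in $S_1$ of a conjugate of $g_m$. Choose $a_1<b_1<a_2<b_2<\cdots$ so that $\|g_{b_j}\|\ge j\|g_{a_j}\|$.

Consider, for each $j$, the condition that $g_{a_j}$ and $g_{b_j}$ have the same characteristic polynomial in a representation $S_1\to\mathrm{SO}(n,1)$. By the Hilbert basis theorem, there is $k$ such that the conditions for $j\le k$ imply all the others. Put
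$$\Gamma=\langle S_1,s_1,\dots,s_k\mid s_jg_{a_j}s_j^{-1}=g_{b_j},\ 1\le j\le k\rangle.$$
This group is torsion-free, and it is word hyperbolic by Bestvina and Feighn [6]. The subgroup $S_1$ is quasiconvex, since the edge groups are cyclic.

In any representation of $\Gamma$ in $\mathrm{Isom}^+(\mathbf H^n)$, the elements $g_{a_j}$ and $g_{b_j}$ have the same translation length for every $j$. In a faithful convex cocompact representation, translation length on $S_1$ would be comparable to $\|\cdot\|$. Thus $MP_n(\Gamma)$ is empty.

It remains to construct a discrete faithful representation. Let $\iota\in\mathrm{Isom}^+(\mathbf H^5)$ be an involution which fixes the axis of $g$ pointwise and exchanges its normal plane in $\mathbf H^3$ with the normal plane of $\mathbf H^3$. It commutes with $g$. So the inclusion of $S_1$ extends to $\Gamma$ by $s_j\mapsto d^{b_j}\iota\, d^{-a_j}$.

The vertices of the Bass–Serre tree correspond to copies of $\mathbf H^3$, and adjacent copies meet orthogonally along a geodesic. Let $V_0,\dots,V_m$ be the copies along a reduced path with $m\ge2$, and put $\ell_i=V_{i-1}\cap V_i$. The geodesics $\ell_i$ and $\ell_{i+1}$ are at distance $2d_i\ge2$ in $V_i$. Let $P_i$ be the hyperplane which orthogonally bisects their common perpendicular. The copies $V_{i-1}$ and $V_{i+1}$ lie on opposite sides of $P_i$, at distance $d_i$ from it.

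In the hyperboloid model, the unit normals to $P_i$ and $P_{i+1}$ which point away from $\ell_{i+1}$ have inner product
$$-\sinh d_i\,\sinh d_{i+1}\,\cosh x<-1.$$
Here $x$ is the distance along $\ell_{i+1}$ between the feet of the two perpendiculars. So the $P_i$ bound nested half-spaces, and $d(V_0,V_m)\ge1$.

Consequently, an element of $\Gamma-S_1$ carries $\mathbf H^3$ either to an orthogonal copy or to a copy at distance at least 1. Such elements are uniformly far from the identity. Since $S_1$ is discrete, the representation is discrete and faithful in $\mathrm{Isom}^+(\mathbf H^5)\subset\mathrm{Isom}^+(\mathbf H^n)$. □

## 10. Proofs of corollaries

*Proof of Corollary* 1. For $n=4$, take $\Gamma=\pi_1(M)$ from Theorem A. The set $MP_4(\Gamma)$ is nonempty, and its closure does not contain the isolated, geometrically infinite point $\rho$. For $n\ge5$, use Theorem C. □

*Proof of Corollary* 2. The point $\rho$ of Theorem A is open in $X_4(\pi_1(M))$. It is therefore interior to $AH_4(\pi_1(M))$, but it does not lie in the open set $MP_4(\pi_1(M))$. □

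*Proof of Corollary* 3. Take $M$ and $T$ from Theorem B. The set $T\cap AH_4(\pi_1(M))$ is totally disconnected, and is open and closed in $AH_4(\pi_1(M))$. So each of its points is a component. As an uncountable compact metric space, it has the cardinality of the continuum. It has empty interior in $T$, so the open set $T$ misses the interior of $AH_4(\pi_1(M))$. Hence none of these points lies in the closure of the interior. □
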